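\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ba}{{\mathbf a}}
\DeclareMathOperator{\dv}{div}

\title{Non-periodic highest waves on water of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional steady gravity waves on water of finite depth, either irrotational or with an arbitrary nonnegative vorticity. We prove that there are uncountably many highest waves which are neither periodic nor solitary. Each of them has exactly one stagnation point, where the profile forms an angle of 120 degrees. The corner is followed by an infinite train of smooth humps, whose shapes can be prescribed in any order from a finite list of any length. We also obtain periodic highest waves with one corner and any number of smooth humps per period. The main tool is a stability estimate for almost highest solitary waves which remains uniform up to stagnation. It comes from the topology of nodal domains and requires no linear theory at the corner.
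\end{abstract}

\maketitle

\section{Introduction}

A steady gravity wave is called highest, or extreme, if its surface reaches the level at which Bernoulli's law forces the fluid to rest relative to the wave. Stokes \cite{Stokes} argued that the profile must have a corner of $120^\circ$ at such a point. The wave he had in mind is periodic and has a corner at every crest. It is natural to ask which other highest waves the equations allow.

For irrotational flows, periodic highest waves were obtained by Toland \cite{Toland}, McLeod \cite{McLeod} and Amick and Toland \cite{ATa}, and a highest solitary wave was found in \cite{ATb}. The value of the angle was confirmed by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl82}. Varvaruca and Weiss \cite{VW11} later removed the assumptions of symmetry and monotonicity from the local analysis. Their theory thus covers much more than the two classical kinds of highest waves.

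There are good reasons to expect other kinds. Periodic waves with unequal crests were computed by Chen and Saffman \cite{ChenSaffman} on deep water and by Vanden-Broeck \cite{VB} on finite depth; see also \cite{Zufiria}. Baesens and MacKay \cite{BM} predicted spatially chaotic waves by treating the horizontal coordinate as time. Subharmonic bifurcations were established by Buffoni, Dancer and Toland \cite{BDT}. For solitary waves, the asymptotic theory of Longuet-Higgins and Fox \cite{LHF} indicates that the speed oscillates as the highest wave is approached. Plotnikov \cite{Pl91} proved that the speed does not determine the wave, and Kozlov \cite{K23,K24} studied this non-uniqueness with vorticity.

The theory of large rotational waves began with Constantin and Strauss \cite{CS} and, in the solitary case, with Wheeler \cite{Wheeler}. Varvaruca \cite{V09} and Varvaruca and Weiss \cite{VW12} showed that a symmetric profile has either a Stokes corner or a horizontal tangent at a stagnation point; recent local results include \cite{DPY,DY}. Our starting point is the paper of Kozlov and Lokharu \cite{KL}. For nonnegative vorticity they followed Stokes waves with a fixed Bernoulli constant up to a solitary wave or a highest wave. The latter is periodic or solitary, and a horizontal tangent is not excluded there. In their diagram of all steady waves the highest waves are expected to form a curve issuing from a highest solitary wave.

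In this paper we show that the set of highest waves near that point of the diagram is much richer. For every nonnegative vorticity, including zero, we construct highest waves with a single corner of $120^\circ$ followed by infinitely many smooth humps. The humps are close to solitary waves of different heights and can be arranged in an arbitrary order (Theorem \ref{thm:main}). We know of no earlier proof that a highest wave can be neither periodic nor solitary, even for irrotational flows.

Joining smooth homoclinic orbits into chains is a classical idea; see Turaev and Shilnikov \cite{TS}, Lin \cite{Lin} and, for waves with surface tension, \cite{BGT}. It relies on inverting the linearized problem. Here the Morse index tends to infinity as stagnation is approached, and the linearization degenerates infinitely often. We replace the inversion by a comparison principle (Proposition \ref{p:nodal}). It bounds the change of the Bernoulli constant by the size of the solutions far from the crest, however sharp the crest is. Degree theory then gives chains whose spacing is independent of the sharpness, and we can pass to the limit.

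\section{Statement of the problem}

We use the non-dimensional variables of \cite{KL}, in which the mass flux and the gravitational constant equal one. In a frame moving with the wave, the stream function $\psi$ and the profile $\eta$ satisfy
\begin{equation}\label{sys:stream}
\begin{aligned}
\Delta\psi+\omega(\psi)&=0 &&\text{for } 0<y<\eta(x),\\
\tfrac12|\nabla\psi|^2+y=r,\quad \psi&=1 &&\text{on } y=\eta(x),\\
\psi&=0 &&\text{on } y=0.
\end{aligned}
\end{equation}
Here $r$ is the Bernoulli constant. Throughout the paper
\[
\omega\in C^{1,\gamma}([0,1]),\quad \omega\ge0,\qquad \Omega(p)=\int_0^p\omega(p')\,dp',
\]
with a fixed $\gamma\in(0,1)$. The pressure and the flow force are
\[
P=r-y-\tfrac12|\nabla\psi|^2+\Omega(1)-\Omega(\psi),\qquad \FF=\int_0^{\eta}(P+\psi_y^2)\,dy .
\]
By a \emph{highest wave} we mean a pair $(\psi,\eta)$ with the following properties. The profile is continuous, $0<\eta\le r$, and $\eta=r$ on a nonempty discrete set. The function $\psi$ is $C^1$ up to the boundary. Away from the stagnation points, where $y=r$, the pair is a $C^{2,\gamma}$ solution of \eqref{sys:stream} with $\psi_y>0$.

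\subsection{Partial hodograph transform}

Where $\psi_y>0$ we take $q=x$ and $p=\psi$ as independent variables and $y=h(q,p)$ as the unknown. In the strip $S=\R\times(0,1)$ the problem becomes
\begin{equation}\label{sys:h}
\dv\ba=0\ \text{ in } S,\qquad \ba_2=h-r\ \text{ on } p=1,\qquad h=0\ \text{ on } p=0,
\end{equation}
where $h_p>0$, $\eta=h(\cdot,1)$ and
\[
\ba=\Big(\frac{h_q}{h_p},\ -\frac{1+h_q^2}{2h_p^2}+\Omega(1)-\Omega(p)\Big).
\]
The Jacobian $A(\nabla h)$ of $\ba$ with respect to $\nabla h$ is symmetric and positive definite. The flow force reads
\[
\FF=\int_0^1\Big(\frac{1-h_q^2}{2h_p^2}+\Omega(1)-\Omega(p)+r-h\Big)h_p\,dp.
\]
For any $h$ vanishing on $p=0$, put $f_1=-\dv\ba$ and $f_2=(\ba_2-h+r)|_{p=1}$. Then
\begin{equation}\label{eq:dS}
\frac{d\FF}{dq}=\int_0^1f_1h_q\,dp+f_2\,h_q(q,1).
\end{equation}
In particular, $\FF$ is constant for solutions.

\subsection{Stream solutions and solitary waves}

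The solutions independent of $q$, with their depths and Bernoulli constants, are
\[
H(p;s)=\int_0^p\frac{dp'}{\sqrt{s^2-2\Omega(p')}},\qquad d(s)=H(1;s),\qquad R(s)=\tfrac12s^2-\Omega(1)+d(s),
\]
where $s>s_0=\sqrt{2\Omega(1)}$. Since $R'(s)=s(1-\int_0^1H_p^3\,dp)$, the function $R$ decreases to a minimum $R_c=R(s_c)$ and then increases. For $r\ge R_c$ let $H^r$ be the stream with $R(s)=r$ and $s\ge s_c$. We denote its depth by $d_-(r)$ and its flow force by $\FF_-(r)$. Note that $H^r$ decreases with $r$, while $r-d_-(r)$ increases from
\[
t_c:=R_c-d(s_c)>0
\]
to infinity.

The flow force of $H(\cdot;s)$, computed with a fixed $r$, has $s$-derivative $(r-R(s))d'(s)$. Hence a second stream with Bernoulli constant $r$, if there is one, has flow force $\FF_+(r)>\FF_-(r)$. If $R_0=R(s_0)$ is finite, this includes the stream with $s=s_0$, whose surface is stagnant. We put $E_1=\FF_+(R_0)-\FF_-(R_0)$ in that case and $E_1=1$ otherwise.

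A \emph{solitary wave} is a solution $h\in C^{2,\gamma}(\overline S)$ with $\inf h_p>0$ which tends to a stream as $|q|\to\infty$ and is not itself a stream. We use two known facts.
\begin{itemize}
\item[(S1)] At least one solitary wave exists. See \cite{GW,HurE}, and \cite{KKL} for the present normalization.
\item[(S2)] Every solitary wave has $r>R_c$ and tends to $H^r$. After a translation it is even and $h_q<0$ for $q>0$, $0<p\le1$. See \cite[Corollary 2.2]{KLW}.
\end{itemize}
Solitary waves are always taken even, and we call $t=r-\eta(0)$ the \emph{crest depth}. The speed at the crest is $\sqrt{2t}$.

\subsection{Statements of main results}

A \emph{pattern} is an even sequence $\sigma:\Z\to\{0,1,\dots,N\}$ such that $\sigma_0=0$ and such that $\sigma$ is $k$-periodic whenever $\sigma_k=0$, $k\ne0$. The symbol $0$ stands for a sharp crest. In particular, any choice of $\sigma_1,\sigma_2,\ldots\in\{1,\dots,N\}$ defines a pattern with a single zero.

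\begin{theorem}[Highest waves with a prescribed pattern]\label{thm:main}
There is $r_*>R_c$ such that for every $N\ge1$ one can find distinct solitary waves with Bernoulli constant $r_*$ and profiles $\eta^1,\dots,\eta^N$, for which the following holds. Given $\varepsilon>0$, there are $E_0,C>0$ such that for every $E\in(0,E_0)$ and every pattern $\sigma$ there exists an even highest wave with
\[
|r-r_*|<\varepsilon,\qquad \FF=\FF_-(r)+E,
\]
together with points $x_j=-x_{-j}$, $j\in\Z$, having these properties:
\begin{itemize}
\item[(i)] $|x_{j+1}-x_j-\lambda^{-1}\log(1/E)|\le C$, where $\lambda=\lambda(r)>0$ is defined by \eqref{eq:SL};
\item[(ii)] the stagnation points are exactly the points $(x_j,r)$ with $\sigma_j=0$, and at each of them the profile forms an angle of $120^\circ$;
\item[(iii)] if $\sigma_j\neq0$, then $\|\eta-\eta^{\sigma_j}(\cdot-x_j)\|_{C^2(K_j)}<\varepsilon$, where $K_j=[\frac{x_{j-1}+x_j}2,\frac{x_j+x_{j+1}}2]$;
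\item[(iv)] if $\sigma_j=0$, then $\eta$ decreases on both sides of $x_j$ until it is within $\varepsilon$ of $d_-(r_*)$, and it remains so on the rest of $K_j$;
\item[(v)] if $\sigma$ is $n$-periodic, then the wave is $x_n$-periodic.
\end{itemize}
\end{theorem}

\begin{corollary}[Non-periodic highest waves]\label{cor:main}
For every $\omega\ge0$, and in particular for $\omega=0$, there are uncountably many highest waves, distinct up to translation, which have exactly one stagnation point and are neither periodic nor solitary. Moreover, given $N$, for every small $E>0$ and every $n\geq1$ there are at least $N^{\lfloor n/2\rfloor}$ periodic highest waves with $\FF-\FF_-(r)=E$ which have one corner and $n-1$ smooth humps per minimal period.
\end{corollary}

The constant $r_*$ and the solitary waves are supplied by the next statement.

\begin{theorem}[Solitary waves]\label{thm:sol}
For every $t\in(0,t_c)$ there is exactly one solitary wave $h^t$ with crest depth $t$, and there are no others. Its Bernoulli constant $r(t)$ is real analytic. There is $r_*>R_c$ such that $r(t)-r_*$ changes sign infinitely often as $t\to0$. A sequence of the waves with $r(t)=r_*$ converges to a highest solitary wave with an angle of $120^\circ$.
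\end{theorem}

Thus the waves of Theorem \ref{thm:main} accumulate, in the $(r,\FF)$-plane, at a point representing a highest solitary wave. Smooth solitary waves exist on both sides of this point, in contrast with the picture suggested in \cite{KL}. Our construction is limited to widely spaced humps and to waves symmetric about their corners. We do not claim that $r_*$, or the wave with a given pattern, is unique.

\section{Preliminaries}

\subsection{The linear problem}

For $k=0,1$ let $X^k$ consist of the functions in $C^{2+k,\gamma}(\overline S)$ vanishing on $p=0$, and let $Y^k=C^{k,\gamma}(\overline S)\times C^{1+k,\gamma}(\R)$. The spaces $X^k_\beta$ and $Y^k_\beta$ consist of the even elements whose product with $\cosh\beta q$ has finite norm. Let $\cH$ be the space of $H^1(S)$ functions vanishing on $p=0$. For $r>R_c$ and $h=H^r+w$ we write \eqref{sys:h} as
\[
\cF(w,r):=\big(-\dv\ba,\ (\ba_2-h+r)|_{p=1}\big)=0 .
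\]
The map $\cF$ is analytic in the H\"older spaces above, where $\inf h_p>0$, and $\cF(0,r)=0$.

For a symmetric, uniformly positive matrix $A$ we put
\[
\cL_Av=\big(-\dv(A\nabla v),\ ((A\nabla v)_2-v)|_{p=1}\big),\qquad
Q_A(v)=\int_SA\nabla v\cdot\nabla v-\int_\R v(q,1)^2dq .
\]
If $h$ is a solution, then $\cL_Ah_q=0$ for $A=A(\nabla h)$. If $h^1,h^2$ are solutions with Bernoulli constants $r_1,r_2$, then
\begin{equation}\label{eq:diff}
v=(h^1-r_1)-(h^2-r_2)
\end{equation}
solves $\cL_Av=0$, where $A$ is the mean of $A(\nabla h)$ over the segment joining $h^1$ and $h^2$. By the strong maximum principle and the Hopf lemma, a solution of $\cL_Av=0$ which is nonnegative near a point with $0<p\le1$ and vanishes at that point vanishes in a neighbourhood of it. We use this repeatedly.

Let $r>R_c$, $H=H^r$ and $A^r=A(\nabla H)=\operatorname{diag}(H_p^{-1},H_p^{-3})$. Since $\int_0^1H_p^3\,dp<1$, the Cauchy--Schwarz inequality gives
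\begin{equation}\label{eq:coer}
\int_0^1A\nabla v\cdot\nabla v\,dp-v(q,1)^2\ge c\int_0^1|\nabla v|^2dp,\qquad v\in\cH,
\end{equation}
on every vertical section where $A$ is close to $A^r$. Hence the first eigenvalue $\lambda^2$ of
\begin{equation}\label{eq:SL}
-\Big(\frac{\varphi'}{H_p^3}\Big)'=\lambda^2\frac{\varphi}{H_p},\qquad \varphi(0)=0,\qquad \frac{\varphi'(1)}{H_p^3(1)}=\varphi(1)
\end{equation}
is positive. We take $\lambda>0$, $\varphi>0$ on $(0,1]$ and $\int_0^1\varphi^2H_p^{-1}dp=1$. The following facts are standard; compare \cite{HurS,Wheeler}.

\begin{lemma}\label{l:lin}
Let $0\le\beta<\lambda$.
\begin{itemize}
\item[(i)] The operator $\cL_{A^r}$ is invertible from $X^k$ to $Y^k$ and from $X_\beta^k$ to $Y_\beta^k$. If $A\to A^r$ in $C^{1+k,\gamma}$ as $|q|\to\infty$, then $\cL_A$ is Fredholm of index zero in these spaces, and $Q_A$ is a compact perturbation of a coercive form on $\cH$.
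\item[(ii)] Let $A$ be close to $A^r$ in $C^{1,\gamma}$ for $q\ge q_0$, and let $v$ be a bounded solution of $\cL_Av=0$ there with $v=0$ on $p=0$. Then $v=O(e^{-3\lambda q/4})$. If also $A-A^r=O(e^{-3\lambda q/4})$, then
\begin{equation}\label{eq:tail}
v=ae^{-\lambda q}\varphi(p)+O(e^{-\lambda'q})\quad\text{for some }\lambda'>\lambda,
\end{equation}
and $a>0$ provided that $v$ is positive for large $q$.
\end{itemize}
The estimates hold in H\"older norms on unit rectangles, locally uniformly in $r$.
\end{lemma}

\begin{proof}
The invertibility follows by the Fourier transform in $q$; see \cite{KM}. Together with the Schauder estimates it shows that $\cL_A$ is semi-Fredholm, and the segment joining $A$ to $A^r$ gives the index. By \eqref{eq:coer}, the form $Q_A$ becomes coercive after adding the integral of $v(q,1)^2$ over a bounded interval.

For (ii) we cut $v$ off near $q=q_0$ and apply a Neumann series, with and without the weight, to obtain the first bound. Then $\cL_{A^r}v=O(e^{-3\lambda q/2})$, and moving the contour in the inverse Fourier transform across the first pole gives \eqref{eq:tail}. To see that $a>0$, take $\mu\in(\lambda,\lambda')$ close to $\lambda$ and find $g(p)$ with $g(0)=0$ and $\cL_{A^r}(e^{-\mu q}g)=-e^{-\mu q}(1,1)$. Then $g=c(\mu^2-\lambda^2)^{-1}\varphi+O(1)$ in $C^1$ with $c>0$, so $g>0$ on $(0,1]$. For large $q$ the function $e^{-\mu q}g$ is a subsolution for $\cL_A$. The Hopf lemma and the comparison principle implied by \eqref{eq:coer} give $v\ge c'e^{-\mu q}g$ with $c'>0$.
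\end{proof}

Part (ii) applies to $v=w$ whenever $w$ is small in $C^{2,\gamma}$ and $\cF(w,r)=0$ for $q\ge q_0$. In that case \eqref{eq:tail} holds in $C^{3,\gamma}$ and we call $a=a(w)$ the \emph{tail coefficient}. Since the remainder is uniform, $a(w)$ is continuous under locally uniform convergence of such solutions.

\subsection{Bounds for the velocity field}

A \emph{hump of width $L$} is an even $C^{2,\gamma}$ solution of \eqref{sys:h} on $|q|\le L$ such that $h_q\le0$ for $q\ge0$ and
\begin{equation}\label{eq:side}
P\ge0,\qquad \psi_y\ge\sqrt{t_c}\qquad\text{on } q=\pm L .
\end{equation}
For $H^r$ we have $P_y=-1$ and $\psi_y\ge\sqrt{2t_c}$. Hence \eqref{eq:side} holds whenever $h$ is $C^2$-close to $H^r$ on $q=\pm L$. In particular, a solitary wave is a hump of any large width.

\begin{proposition}\label{p:bounds}
For a hump with crest depth $t$ the following holds, with constants depending only on $\omega$ and an upper bound for $r$:
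\begin{itemize}
\item[(i)] $|\nabla\psi|^2\le C(r-y)$;
\item[(ii)] $\psi_y(x,\eta(x))$ is nondecreasing on $[0,L]$;
\item[(iii)] $r-\eta(x)\le\max\{2t,C|x|\}$;
\item[(iv)] $\psi_y\ge c\sqrt t$ everywhere. If $x_1\geq0$ and $\psi_y(x_1,\eta(x_1))\ge m>0$, then $\psi_y\ge c(m,\kappa)>0$ for $x_1+\kappa\le x\le L$ and any $\kappa>0$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i) and (ii) we use the pressure, as in \cite{V08,V09,KL}. A computation gives
\[
\Delta P+b\cdot\nabla P=-2(1+\omega\psi_y)|\nabla\psi|^{-2}<0
\]
with a locally bounded $b$, and $P_y=-1$ on the bottom. Thus $P\ge0$. It follows that $\nabla\psi$ is bounded, so $1-\psi\le C(r-y)$, and using $P\geq0$ again we obtain (i).

Let $\theta$ be the inclination of the surface, $s$ its arc length, $T$ the unit tangent, $n$ the outer normal and $V=\sqrt{2(r-\eta)}$ the speed. Differentiating $\nabla\psi=Vn$ along the surface gives
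\begin{equation}\label{eq:surf}
VV_s=-\sin\theta,\qquad \psi_{nT}=V_s,\qquad \psi_{nn}=V\theta_s-\omega(1).
\end{equation}
Hence $\cos\theta+V^2\theta_s=-\partial_nP\ge0$, and (ii) follows from
\[
(V\cos\theta)_s=-V^{-1}\sin\theta\,(\cos\theta+V^2\theta_s).
\]

Let $x>0$ and $\tau=r-\eta(x)\ge2t$. Integrating $\Delta\psi\le0$ over the part of the fluid above the level $\eta(x)$ and using (i), we get
\[
2\int_t^\tau\sqrt{2\tau'}\,d\tau'\le\int V\,ds\le\int_{-x}^x\psi_y(x',\eta(x))\,dx'\le Cx\sqrt\tau .
\]
This proves (iii).

Since $\psi$ is superharmonic, \eqref{eq:side} gives $\psi\ge cy$, and so $\psi_y\ge c$ on the bottom. Next, $\Delta\psi_y\le K\psi_y$ with $K=\max|\omega'|$. We compare $\psi_y$ with small multiples of $e^{My}\zeta(x)$, where $M$ is large, using (ii) on the surface. For the first claim of (iv) we take $\zeta=1$. For the second we take $\zeta=\sin\frac{\pi(x-x_1)}{2\kappa}$ on $[x_1,x_1+\kappa]$ and $\zeta=1$ afterwards.
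\end{proof}

A lower bound for $\psi_y$ bounds $h_p$, $1/h_p$ and $h_q$. It then bounds $h$ in $C^{3,\gamma}$ on any shorter interval of $q$, by the estimates of \cite{LT} and the Schauder theory; see \cite{CS,Wheeler}.

\subsection{Compactness and the angle at the crest}

We need the following local result of Varvaruca and Weiss \cite{VW12}; see also \cite[Theorem 5.2]{V09}. Consider a solution near a stagnation point which is classical away from that point, satisfies $|\nabla\psi|^2\le C(r-y)$, and whose surface is a continuous injective curve. Then the surface has there a symmetric corner of $120^\circ$, a horizontal tangent, or a horizontal cusp. The cusp is impossible for an even graph.

\begin{proposition}\label{p:comp}
Let $h_n$ be humps with widths $L_n\to L\in(0,\infty]$, Bernoulli constants $r_n\to r\ge R_c$, crest depths $t_n\to t\ge0$ and flow forces tending to $\FF$, where $|\FF-\FF_-(r)|<E_1$. Then a subsequence is bounded in $C^{3,\gamma}$ on $\kappa\le q\le L_n-\kappa$ for every $\kappa>0$. It converges on $0<|q|<L$ to a solution $h$ with $\eta(0+)=r-t$. Furthermore:
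\begin{itemize}
\item[(i)] if $t>0$, the bounds and the convergence extend across $q=0$;
\item[(ii)] if $t=0$, then $(0,r)$ is the only stagnation point, $\nabla\psi$ is continuous there, and the profile forms an angle of $120^\circ$;
\item[(iii)] if $L=\infty$ and $\FF=\FF_-(r)$, then $h\to H^r$ as $|q|\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
For $t>0$ the bounds follow from Proposition \ref{p:bounds}(iv). Let $t=0$ and extend $\psi_n$ by $1$ above the surface. Along a subsequence, the monotone profiles converge pointwise and the uniformly Lipschitz functions $\psi_n$ converge locally uniformly. By Proposition \ref{p:bounds}(iii) we have $\eta(0+)=r$.

Suppose that $\eta=r$ on some interval $(0,x_0)$. The surface parts $V\,ds$ of the measures $-\Delta\psi_n$ tend to zero over this interval. Hence $\Delta\psi=-\omega(\psi)\mathbf 1_{\{y<r\}}$ there. By unique continuation from $y>r$, the function $\psi$ coincides for $0<x<x_0$, $0<y<r$ with the solution of $U''+\omega(U)=0$, $U(r)=1$, $U'(r)=0$. Since $U(0)=0$, this is the stream with a stagnant surface. Dominated convergence gives $r=R_0$ and $\FF=\FF_+(R_0)$, contrary to the assumption.

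Thus $\eta(x)<r$ for $x>0$. Every interval $(x,2x)\subset(0,L)$ contains a point where $|\eta_n'|\le r_n/x$, and at that point $\psi_{n,y}\geq c(x)>0$ on the surface. Proposition \ref{p:bounds}(iv) now gives the asserted bounds, while Proposition \ref{p:bounds}(i) gives the continuity of $\nabla\psi$.

Let us exclude a horizontal tangent. The function $u=1-\psi\ge0$ is subharmonic, with $\Delta u\ge V\,ds$. Let $z$ be a surface point at a small depth $\tau=r-y$. The measure $\Delta u$ of the disc $B(z,\tau/4)$ is at least $c\tau^{3/2}$. By the mean value formula, $u\ge c\tau^{3/2}$ somewhere in $B(z,\tau/2)$. As $u$ is nonincreasing in $|x|$ and in $y$, we conclude that
\[
u(0,r-\tfrac32\tau)\ge c\tau^{3/2}.
\]
If the tangent were horizontal, the functions $\tau^{-3/2}u(\tau X,r+\tau Y)$ would converge along a sequence $\tau\to0$ to a nonzero harmonic function $u_0$ in $Y<0$ with $0\le u_0\le C|Y|^{3/2}$. This contradicts the Hopf lemma, and (ii) is proved.

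In case (iii) the monotone solution $h$ tends to a stream with Bernoulli constant $r$ and flow force $\FF_-(r)$, which must be $H^r$.
\end{proof}

\subsection{Nodal domains}

The next statement is the main tool. Its proof combines the sliding method \cite{BN} with a planar argument of the kind used by Frank and Lenzmann \cite{FL}.

\begin{proposition}\label{p:nodal}
\begin{itemize}
\item[(a)] Let $h^1,h^2$ be humps of width $L$ which are not streams. If the function \eqref{eq:diff} is positive on $p=0$ and on $q=\pm L$, then $v(0,1)\ne0$.
\item[(b)] If $h^1\ne h^2$ are solitary waves with the same Bernoulli constant and $v=h^1-h^2$, then
\begin{equation}\label{eq:nonzero}
v(0,1)\ne0,\qquad\int_\R v(q,1)\,dq\ne0 .
\end{equation}
\item[(c)] Let $h$ be a solitary wave, $A=A(\nabla h)$ and $\cL_Av=0$. If $v$ is even, and positive on $p=0$ and for large $|q|$, then $v(0,1)\neq0$. If $v\in\cH\setminus\{0\}$ is even, then \eqref{eq:nonzero} holds. If $v\in\cH$ is odd, then it is a multiple of $h_q$.
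\end{itemize}
\end{proposition}

\begin{proof}
A nodal domain is a component of $\{v\ne0\}\cap\{0<p\le1\}$. When $v>0$ on $p=0$, one nodal domain contains a neighbourhood of the bottom and of the lateral sides, or of infinity. We disregard it. For any other nodal domain $D$ we have $v\mathbf 1_D\in\cH$ and $Q_A(v\mathbf 1_D)=0$. Hence $D$ meets the top $p=1$. The form $Q_A$ vanishes on the span of these functions and is a compact perturbation of a coercive form. Therefore there are only finitely many nodal domains.

\emph{Step 1: in case (c), for even $v$, every $D$ meets the axis $q=0$.} If $\phi$ is smooth with compact support in $\{q>0,\ 0<p\le1\}$, then
\[
Q_A(\phi)=\int_S h_q^2\,A\nabla(\phi/h_q)\cdot\nabla(\phi/h_q)\ge0 .
\]
By density, $Q_A(\phi)\ge0$ for all $\phi\in\cH$ vanishing for $q\le0$. If equality holds, then $|\phi|$ is a minimizer and solves the linear problem in $q>0$. So $\phi$ either vanishes identically or has no zeros in the open half-strip. If $D\subset\{q>0\}$, we apply this to $v\mathbf 1_D$ and find that $D$ is the whole half-strip. Then $v=0$ and, by the Hopf lemma, $v_q\ne0$ on the axis, which contradicts evenness.

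For odd $v$ we apply the same alternative to $(v-ch_q)\mathbf 1_{\{q>0\}}$, with $c$ chosen so that this function has an interior zero. This proves the last claim of (c).

\emph{Step 2: the same is true in cases (a) and (b).} Suppose that $D\subset\{q>0\}$. Put $k^i=h^i-r_i$, and label the solutions so that $k^1>k^2$ in $D$. Both functions are strictly decreasing in $q>0$ for $p>0$. Define $T>0$ on $D$ by
\[
k^1(q+T,p)=k^2(q,p).
\]
In case (a), moving to the right from a point of $D$ we meet a zero of $v$ before $q=L$; so $T$ exists and $q+T<L$. In case (b) it exists because $h^1$ decreases to $H^r<h^2$. The function $T$ is continuous and tends to zero at the points of $\overline D\setminus D$ with $p>0$. Such points exist.

Suppose that $T$ attains its supremum $\tau$ at a point of $D$. Near that point $k^2-k^1(\cdot+\tau,\cdot)$ is a nonnegative solution of a problem $\cL_Au=0$ and has a zero. So it vanishes nearby, and $T\equiv\tau$ in $D$, which is impossible. This settles (a), where $\overline D$ is compact and does not meet the bottom.

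In case (b) the functions $(h^i-H^r)/p$ are continuous, positive and strictly decreasing in $q\geq0$ up to $p=0$, by the Hopf lemma. So $T$ extends continuously to the bottom. If the supremum is attained there, then $v_p\neq0$ at that point and a half-disc around it lies in $D$. The Hopf lemma gives the same contradiction.

Finally, \eqref{eq:tail} shows that $T\to\lambda^{-1}\log(a_1/a_2)$ as $q\to\infty$ in $D$, where $a_i>0$ are the tail coefficients. If the supremum $\tau>0$ is not attained, it equals this limit. Then $a_1>a_2$, so $D$ contains all points with large $q$. There $k^2-k^1(\cdot+\tau,\cdot)$ is a positive solution whose coefficient in \eqref{eq:tail} is $a_2-a_1e^{-\lambda\tau}=0$. This contradicts Lemma \ref{l:lin}.

\emph{Step 3: conclusion.} In each $D$ choose a simple arc from a top point with $q>0$ to an interior point of the axis, lying otherwise in $S\cap\{q>0\}$. Together with its mirror image it forms an arch in $D$ around $(0,1)$. These finitely many arches are disjoint, and hence nested. Each nodal domain lies on one side of the arch of any other.

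It follows that $v$ does not change sign inside the innermost arch, and so $v(0,1)\ne0$. If there are no arches, then $v\ge0$ everywhere and the conclusion is the same. When $v=0$ on the bottom, $v$ also does not change sign outside the outermost arch. Then $v_p(q,0)\ne0$ for all $q$, and the divergence theorem gives
\[
\int_\R v(q,1)\,dq=\int_\R A_{22}\,v_p(q,0)\,dq\ne0 .\qedhere
\]
\end{proof}

\subsection{Degree theory}

\begin{lemma}\label{l:deg}
Let $\cG:\mathcal U\to Y$ be a smooth Fredholm map of index zero, defined on an open subset of a Banach space. Let $\cB\subset Y$ be a compact convex set containing $0$. Assume that $\Sigma=\cG^{-1}(\cB)$ is compact and that $\cG^{-1}(0)$ is a single point, at which $D\cG$ is invertible. Let $\cK$ be a finite or countable product of compact intervals. Then for every continuous map $(\Phi,\Psi):\Sigma\times\cK\to\cB\times\cK$ there is a point with
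\[
\cG(x)=\Phi(x,\xi),\qquad \xi=\Psi(x,\xi).
\]
\end{lemma}

\begin{proof}
By compactness and Schauder's approximation, we may assume that $\cK$ is a cube in $\R^m$ containing $0$ and that $\Phi$ takes values in a finite-dimensional convex subset of $\cB$. We extend $(\Phi,\Psi)$ continuously to $\mathcal U\times\R^m$ with values in the same convex sets. Choose a finite-dimensional subspace $Y_0$ which contains the range of $\Phi$ and is transversal to $\cG$ on $\Sigma$. Near $\Sigma$ the set $\cG^{-1}(Y_0)$ is a manifold $\mathcal M$ of dimension $\dim Y_0$. All zeros of the homotopy
\[
(\cG(x)-\mu\Phi(x,\xi),\ \xi-\mu\Psi(x,\xi)),\qquad 0\le\mu\le1,
\]
on $\mathcal M\times\R^m$ lie in the compact set $(\Sigma\cap\mathcal M)\times\cK$. For $\mu=0$ there is exactly one zero, and it is nondegenerate. The Brouwer degree modulo $2$ gives a zero for $\mu=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:sol}}

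\subsection{The curve of solitary waves}

Every solitary wave has $t<t_c$. Indeed, otherwise $t=r'-d_-(r')$ for some $r'\in[R_c,r)$. The function $(h-r)-(H^{r'}-r')$ is then negative on the bottom, nonpositive on the top and zero at $(0,1)$. This contradicts the maximum principle and the Hopf lemma.

The Bernoulli constants of solitary waves are bounded. Indeed, the flow force on the axis gives
\[
\FF_-(r)\ge r\eta(0)-\tfrac12\eta(0)^2\ge\tfrac12r(r-t_c),
\]
while $\FF_-(r)=O(\sqrt r)$ as $r\to\infty$.

Two distinct solitary waves have different crest depths. For $r_1=r_2$ this is Proposition \ref{p:nodal}(b). For $r_1<r_2$ the function \eqref{eq:diff} equals $r_2-r_1>0$ on the bottom, and its limit at infinity is at least $r_2-r_1$. So Proposition \ref{p:nodal}(a) applies with a large $L$.

For a small $\beta>0$ consider
\[
\cG_t(w,r)=\big(\cF(w,r),\ r-d_-(r)-w(0,1)-t\big),\qquad (w,r)\in X^0_\beta\times\R .
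\]
At a solitary wave $D\cG_t$ is Fredholm of index zero. If $(\phi,\rho)$ lies in its kernel, then $v=\phi+\rho(\partial_rH^r-1)$ solves $\cL_Av=0$ and $v(0,1)=0$. Since $\partial_rH^r\le0$, Proposition \ref{p:nodal}(c) gives first $\rho=0$ and then $\phi=0$. Thus
\begin{equation}\label{eq:inv}
D\cG_t\ \text{ is invertible at every solitary wave.}
\end{equation}

The set of crest depths is therefore open in $(0,t_c)$, and it is nonempty by (S1). It is closed by Proposition \ref{p:comp}: the limit is not a stream, because $r-t>d_-(r)$. So there is exactly one wave $h^t=H^{r(t)}+w^t$ for each $t\in(0,t_c)$. By \eqref{eq:inv} it depends analytically on $t$.

\subsection{The Morse index}

Let $Q_t$ be the form $Q_A$ with $A=A(\nabla h^t)$, restricted to even functions, and let $i(t)$ be its Morse index. The following phenomenon goes back to Plotnikov \cite{Pl91}; see also \cite{BDT,K23}. We give a direct proof.

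\begin{lemma}\label{l:index}
We have $i(t)\to\infty$ as $t\to0$.
\end{lemma}

\begin{proof}
In the physical variables $Q_t(\phi)=\iint\psi_y^2|\nabla\phi|^2dx\,dy-\int\phi(x,\eta)^2dx$. Let $\phi=v/\psi_y$, where $v$ has compact support and vanishes near the bottom. Integration by parts and \eqref{eq:surf} give
\[
Q_t(\phi)=\iint\big(|\nabla v|^2-\omega'(\psi)v^2\big)dx\,dy-\int\Big(\frac{\cos\theta}{V^2}+\theta_s-\frac{\omega(1)}V\Big)v^2ds .
\]
Put $\rho=|x|+r-y$ and $v=f(\log\rho)$, where $0\le f\le1$ is smooth and supported in $(\log4t,\log\rho_1)$, and $\rho_1$ is small. On each half of the surface $\rho$ is monotone. On the part where $v\neq0$ we have $c\rho\le|x|\le\rho$, by Proposition \ref{p:bounds}(iii).

The double integral is at most $4\int f'^2+C\rho_1^2$. Since $|\theta|<\pi/2$, integration by parts gives $|\int\theta_sv^2ds|\le2\pi\int|ff'|$. Since $ds\le dx+V|dV|$ and $V\le\sqrt{2\rho_1}$, for small $\rho_1$ we have
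\[
\omega(1)\int\frac{v^2}V\,ds\le\frac12\int\frac{v^2}{V^2}\,dx+C\sqrt{\rho_1}.
\]
Finally,
\[
\int\frac{v^2}{V^2}\,dx\ge\int_{x>0}\frac{f^2}\rho\,dx=\int\frac x\rho\,(f^2-2ff')\,d\log\rho\ge c\int f^2-2\int|ff'| .
\]
Altogether
\[
Q_t(\phi)\le4\int f'^2+C\int|ff'|-\frac c2\int f^2+C\sqrt{\rho_1}.
\]
The right-hand side is negative if $f$ is any translate of a sufficiently wide dilation of a fixed bump function. The number of such translates with disjoint supports in $(\log 4t,\log\rho_1)$ tends to infinity as $t\to0$.
\end{proof}

\subsection{Oscillation of the Bernoulli constant}

Let a dot denote $d/dt$. By \eqref{eq:inv}, the kernel of the full derivative $D\cF$ is spanned by $(\dot w,\dot r)$. Hence $Q_t$ is degenerate exactly when $\dot r(t)=0$, and then its kernel is spanned by $\dot w$. If $r(t)$ were constant, the kernel would be one-dimensional for all $t$ and the index would be constant, contrary to Lemma \ref{l:index}. So the zeros of $\dot r$ are isolated.

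Consider the plane curve
\[
\Gamma(t)=(r(t),M(t)),\qquad M(t)=\int_\R w^t(q,1)\,dq .
\]
It is injective by Proposition \ref{p:nodal}(b), and $\dot\Gamma\ne0$ by Proposition \ref{p:nodal}(c). Let $\vartheta(t)$ be a continuous argument of $\dot\Gamma$. We relate $\vartheta$ to the index by the classical rule for folds; compare \cite{Maddocks}. Differentiating the equations for $h^t$ and $H^r$, and using the same letters for the bilinear forms, we find
\[
Q_t(\dot w,\phi)=-\dot r\,m_t(\phi),\qquad m_t(\phi)=\int_S\big(A(\nabla h^t)-A^r\big)\nabla\partial_rH^r\cdot\nabla\phi .
\]
For exponentially decaying $\phi$ we also have $m_t(\phi)=Q_t(\partial_rH^r,\phi)+\int\phi(q,1)\,dq$.

Let $\dot r(t_0)=0$, so that $m_{t_0}(\dot w)=\dot M(t_0)\ne0$. Near $t_0$ the operator representing $Q_t$ in $\cH$ has one small eigenvalue $\mu(t)$. Its eigenvector $e_t$ can be chosen continuous, with $e_{t_0}=\dot w(t_0)$. From $\mu\langle\dot w,e_t\rangle=-\dot r\,m_t(e_t)$ we see that $\mu$ has the sign of $-\dot r\dot M$. So the index increases by one when $\dot\Gamma$ passes the vertical direction clockwise, and decreases by one when it passes counterclockwise. In other words, $i(t)+\lfloor\vartheta(t)/\pi+\frac12\rfloor$ is constant away from the zeros of $\dot r$. Lemma \ref{l:index} yields
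\begin{equation}\label{eq:wind}
\vartheta(t)\to-\infty\qquad\text{as } t\to0 .
\end{equation}

If $r(t)$ has no limit as $t\to0$, let $r_*$ be any number strictly between its lower and upper limits. Otherwise let $r_*$ be the limit. Suppose in this case that $r(t)-r_*$ does not change sign for small $t$, say $r(t)\le r_*$. Fix a small $t'$ with $r(t')<r_*$ and $\dot r(t')\ne0$. The equation $r(t)=r(t')$ has a finite number $n$ of roots in $(0,t')$. There are also arbitrarily small $b$ such that $r\le r(b)$ on $[b,t']$.

Following Hopf \cite{Hopf}, let $\Theta(s,s')$ be the continuous argument of $\Gamma(s')-\Gamma(s)$ on the triangle $b\le s\le s'\le t'$, with $\Theta(s,s)=\vartheta(s)$. On the side $s=b$ the chord stays in a closed half-plane. On the side $s'=t'$ it is vertical at most $n$ times. Hence $|\vartheta(t')-\vartheta(b)|\le(n+2)\pi$, which contradicts \eqref{eq:wind}.

Thus $r(t)-r_*$ changes sign infinitely often, and in particular $r_*>R_c$. The last claim of Theorem \ref{thm:sol} follows from Proposition \ref{p:comp}. \qed

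\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

Fix distinct points $t^1,\dots,t^N$ at which $r(t)-r_*$ changes sign, and let $\eta^i$ be the profile of $h^{t^i}$. Let $\bar t<t_c$ be the largest of them and put
\[
\cT=\{t\in(0,\bar t\,]:\ r(t)=r_*\}.
\]
For each $t\in\cT$ we shall construct a smooth wave with the given pattern, in which the symbol $0$ stands for a crest of depth $t$. All constants below are independent of $t\in\cT$ and of the pattern. We let $r$ vary in a small interval $I=[r_*-\varepsilon_0,r_*+\varepsilon_0]\subset(R_c,\infty)$ and fix $0<\beta<\min_I\lambda$.

\subsection{The smooth humps}\label{s:smooth}

Fix a smooth function $Z\not\equiv0$ with compact support in $S$, odd in $q$ and nonnegative for $q>0$. We identify it with $(Z,0)\in Y^1$. Then $\int_SZh_q\ne0$ for every solitary wave.

Let $\cL^i$ be the linearization at $h^{t^i}$. We choose an even, compactly supported $\Pi^i\in Y^1$ as follows. If $\cL^i$ has an even null function $\phi$, we take $\Pi^i=(\Pi,0)$ with $\int_S\Pi\phi\ne0$. Otherwise we take $\Pi^i=\cL^i\zeta$, where $\zeta\in X^1$ is even and compactly supported, and $\zeta(0,1)=1$. The operator
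\begin{equation}\label{eq:border}
(v,b,c)\mapsto\Big(\cL^iv-b\,\Pi^i-cZ,\ v(0,1),\ \int_SvZ\Big),\qquad X^1\times\R^2\to Y^1\times\R^2,
\end{equation}
is then invertible. Indeed, it has index zero, and elements of its kernel decay exponentially. For the odd part, pairing with $h_q$ gives $c=0$; this part is then a multiple of $h_q$, and so it vanishes. For the even part, the choice of $\Pi^i$ gives $b=0$, and Proposition \ref{p:nodal}(c) applies.

The implicit function theorem in $X^1_\beta$ now gives $w^i(\tau,r)$ and $\pi^i(\tau,r)\in\R$, defined near $(t^i,r_*)$, such that
\[
\cG_\tau(w^i,r)=(\pi^i\,\Pi^i,0).
\]
By \eqref{eq:inv} we have $\partial_r\pi^i\ne0$, and $\pi^i$ vanishes exactly when $r=r(\tau)$. So $\pi^i(\cdot,r_*)$ changes sign at $t^i$. We choose a short closed interval $J^i$ around $t^i$, replace $\Pi^i$ by $-\Pi^i$ if necessary, and then decrease $\varepsilon_0$. In this way we arrange that, for all $r\in I$,
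\begin{equation}\label{eq:ends}
\pi^i<0\ \text{ at the left end of } J^i,\qquad \pi^i>0\ \text{ at the right end of } J^i .
\end{equation}
We take $J^i$ and $I$ so small that $H^r+w^i(\tau,r)$ stays close to $h^{t^i}$, well within the given $\varepsilon$. Then the tail coefficients stay positive, and the operators \eqref{eq:border} formed at these functions are uniformly invertible.

\subsection{Uniform stability of the sharp hump}

Fix a small positive $\delta<\min\{\varepsilon_0,\varepsilon/4,t_c-\bar t\}$. We require that, for $r\in I$, perturbations of $H^r$ of size $\delta$ in $C^{2,\gamma}$ are small enough for \eqref{eq:coer}, Lemma \ref{l:lin}(ii) and \eqref{eq:side}.

Given $L$ and $\delta_1$, let $\cB$ be the set of even $f\in Y^1$ supported in $L\le|q|\le L+1$ with $\|f\|_{Y^1}\le\delta_1$. It is convex and compact in $Y^0_\beta$. Let $\Sigma_t$ be the set of all $(w,r)\in X^0_\beta\times I$ with $h_p>0$ such that
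\[
\cG_t(w,r)\in\cB\times\{0\},\qquad w_q\le0\ \text{ for } q\ge0,\qquad\|w\|_{C^{2,\gamma}(|q|\ge L-2)}\le\delta .
\]

\begin{proposition}\label{p:sharp}
There are $L,\delta_1,c,C>0$ such that the following holds for all $t\in\cT$. The set $\Sigma_t$ is compact, and it is relatively open in $\cG_t^{-1}(\cB\times\{0\})$. It contains exactly one zero of $\cG_t$, namely $(w^t,r_*)$. All its elements satisfy
\begin{equation}\label{eq:sharp}
\|w\|_{C^{3,\gamma}(|q|\ge L-2)}\le\delta/2,\qquad|r-r_*|\le\delta,\qquad c\le a(w)\le C .
\end{equation}
\end{proposition}

\begin{proof}
For $(w,r)\in\Sigma_t$ the function $h=H^r+w$ is a hump of width $L$. By \eqref{eq:dS}, its flow force is $\FF_-(r)+O(\delta_1)$. It is not a stream, since $w(0,1)\ge t_c-\bar t>\delta$.

\emph{The choice of $L$.} Take any sequence of such solutions with $L_n\to\infty$, $\delta_{1,n}\to0$ and $t_n\in\cT$. By Proposition \ref{p:comp} and the Schauder estimates, a subsequence is bounded in $C^{3,\gamma}(q\ge1)$ and converges locally to a solution tending to $H^r$. By monotonicity, $\sup_{q\ge L_n-3}|w_n|\to0$. The Schauder estimate for the linear problem satisfied by $w_n$ then gives $\|w_n\|_{C^{3,\gamma}(q\ge L_n-2)}\to0$. The same argument applies to the waves $w^{t_n}$. Hence the first bound in \eqref{eq:sharp} holds for large $L$ and small $\delta_1$, both on $\Sigma_t$ and for $w^t$. We fix such an $L$. In particular $(w^t,r_*)\in\Sigma_t$, and by Theorem \ref{thm:sol} it is the only zero of $\cG_t$ there.

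\emph{The bound for $r$.} Consider
\[
v=(h-r)-(h^t-r_*)=(r_*-r)+(H^r-H^{r_*})+w-w^t .
\]
The first two terms on the right have the same sign, and $|w-w^t|\le\delta$ on $q=\pm L$. If $|r-r_*|>\delta$, then $v$ has a strict sign on the bottom and on $q=\pm L$. Proposition \ref{p:nodal}(a) gives $v(0,1)\ne0$. This is false, because both humps have crest depth $t$.

\emph{The choice of $\delta_1$.} With $L$ fixed, take any sequence with $\delta_{1,n}\to0$ and $t_n\in\cT$. By Proposition \ref{p:comp} and the first bound in \eqref{eq:sharp}, a subsequence converges on $q>0$ to a monotone, decaying solution of $\cF=0$. This solution is nonzero, since $w(0+,1)\ge t_c-\bar t$. Therefore it has $w_q<0$ for $p>0$, $w_{qp}<0$ for $p=0$, and a positive tail coefficient. It follows that for small $\delta_1$ the last bound in \eqref{eq:sharp} holds, and also $w_q\le-cp$ for $L-1\le q\le L+2$.

\emph{Compactness and openness.} Now let $t$ be fixed. By Proposition \ref{p:bounds}(iv) and \eqref{eq:sharp}, the set $\Sigma_t$ is bounded in $C^{3,\gamma}$. Its elements decay like $e^{-\lambda q}$, uniformly. Hence it is compact.

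Let $(\tilde w,\tilde r)\in\cG_t^{-1}(\cB\times\{0\})$ be close to $(w,r)\in\Sigma_t$. In view of \eqref{eq:sharp}, we only have to check that $\tilde w$ is monotone. For any $\kappa>0$ we have $w_q\le-c(\kappa)p$ on $\kappa\le q\le L+2$, by the previous step and the Hopf lemma. Thus $\tilde w_q\le0$ there. On $q>L+2$ we test the equation for $\tilde w_q$ with its positive part and use \eqref{eq:coer}. On $0<q<\kappa$ we do the same, using the inequality $\int_0^\kappa\phi(q,1)^2dq\le C\kappa\iint|\nabla\phi|^2$ for functions vanishing on the axis and on the bottom. For small $\kappa$ we obtain $\tilde w_q\le0$ in both regions.
\end{proof}

\subsection{Construction of a chain}

Fix a pattern $\sigma$. Our parameters are $(w,r)\in\Sigma_t$, numbers $\tau_j\in J^{\sigma_j}$ for $\sigma_j\ne0$, and numbers $y_j\in[-1,1]$ for $j\in\Z$. We require that $\tau_{-j}=\tau_j$ and $y_{-j-1}=y_j$, and that both sequences have all the periods of $\sigma$. The set $\cK$ of such $\xi=(\tau_j,y_j)$ is a finite or countable product of compact intervals.

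Let $\chi_0$ be an even cut-off function, of fixed shape, equal to $0$ for $|q|\le L-2$ and to $1$ for $|q|\ge L-1$. Put
\[
W_j=w^{\sigma_j}(\tau_j,r)\ \text{ if }\sigma_j\ne0,\qquad W_j=\chi_0w\ \text{ if }\sigma_j=0 .
\]
The sharp crest has been cut out, so $W_j=O(e^{-\lambda|q|})$ in $C^{3,\gamma}$ uniformly in $t$. Since $\|\chi_0w\|_{X^1}\le C\delta$ with $C$ independent of $L$, we may assume that the linearization at $H^r+\chi_0w$ is uniformly invertible. With $a_j=a(W_j)$ we define
\begin{equation}\label{eq:gaps}
x_0=0,\qquad x_{j+1}-x_j=\ell_j:=\frac1\lambda\Big(\log\frac{2\lambda^2a_ja_{j+1}}E+y_j\Big),\qquad U=\sum_jW_j(\cdot-x_j).
\end{equation}
Note that $e^{-\lambda\ell_j}$ is comparable with $E$. For $\sigma_j\neq0$ we write $\Pi_j=\Pi^{\sigma_j}(\cdot-x_j)$, $Z_j=Z(\cdot-x_j)$ and $\pi_j=\pi^{\sigma_j}(\tau_j,r)$.

\begin{lemma}\label{l:chain}
For small $E$ there are $v\in X^1$ and numbers $b_j,c_j$, all of size $O(E)$, such that
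\begin{equation}\label{eq:chain}
\cF(U+v,r)=\sum_j\cF(W_j,r)(\cdot-x_j)+\sum_{\sigma_j\ne0}(b_j\Pi_j+c_jZ_j)
\end{equation}
and $v(x_j,1)=\int_SvZ_j=0$ whenever $\sigma_j\ne0$. The function $v$ is even, and it is $x_n$-periodic if $\sigma$ is $n$-periodic. The numbers $b_j$, and the function $v$ in $C^{2,\gamma}_{\rm loc}$, depend continuously on the parameters.
\end{lemma}

\begin{proof}
If $G$ is smooth and $G(0)=0$, then $|G(\sum z_j)-\sum G(z_j)|\le C\sum_{j<k}|z_j||z_k|$. The same estimate holds in local H\"older norms. Hence the error in \eqref{eq:chain} for $v=0$, $b_j=c_j=0$ is bounded in $Y^1$ by
\[
C\sup_q\sum_{j<k}e^{-\lambda|q-x_j|-\lambda|q-x_k|}\le CE .
\]

Consider the linearization of \eqref{eq:chain} and of the constraints, acting on $X^1\times\ell^\infty\times\ell^\infty$. We claim that it is uniformly invertible. Let $\ell=\inf\ell_j$, so that $\ell_j=\ell+O(1)$. Choose a partition of unity $\zeta_j$ with $\zeta_j=1$ for $|q-x_j|\le\ell/3$ and $\zeta_j=0$ for $|q-x_j|\geq3\ell/4$. Choose also cut-offs $\tilde\zeta_j$ equal to $1$ on the support of $\zeta_j$ and to $0$ for $|q-x_j|\ge5\ell/6$. The derivatives of these functions can be taken to be $O(1/\ell)$.

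On the support of $\tilde\zeta_j$ the linearization differs by $o(1)$, as $E\to0$, from that of the single block $W_j$. The latter is the invertible operator \eqref{eq:border} if $\sigma_j\ne0$, and the invertible linearization at $H^r+\chi_0w$ if $\sigma_j=0$. Estimating $(\zeta_jv,b_j,c_j)$ by means of the inverse for the $j$th block and taking the supremum over $j$ gives a uniform a priori bound. Solving the $j$th block problem with the right-hand side multiplied by $\zeta_j$, multiplying the solution by $\tilde\zeta_j$ and summing gives a right inverse up to an error $o(1)$. This proves the claim.

The contraction principle now gives a solution of size $O(E)$, unique in a ball of fixed radius. Uniqueness implies the symmetries. It also implies continuity: if the parameters converge, then every local limit of the solutions solves the limiting problem and lies in the same ball.
\end{proof}

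Let $\FF_j$ be the flow force of $H^r+U+v$ on the section $q=m_j=\frac12(x_j+x_{j+1})$. By \eqref{eq:tail}, near this section
\[
U+v=e^{-\lambda\ell_j/2}\big(a_je^{-\lambda(q-m_j)}+a_{j+1}e^{\lambda(q-m_j)}\big)\varphi(p)+o(\sqrt E)\quad\text{in } C^1 .
\]
For any $h=H+u$ with $H=H^r$ and $u=0$ on the bottom, a direct computation (see \cite{KLW}) gives
\[
2(\FF-\FF_-(r))=\int_0^1\Big(\frac{u_p^2}{h_pH_p^2}-\frac{u_q^2}{h_p}\Big)dp-u(q,1)^2 .
\]
Since $\int_0^1\varphi'^2H_p^{-3}dp-\varphi(1)^2=\lambda^2$, we obtain, uniformly in all parameters,
\begin{equation}\label{eq:Sj}
\FF_j-\FF_-(r)=2\lambda^2a_ja_{j+1}e^{-\lambda\ell_j}+o(E)=E\,(e^{-y_j}+o(1)).
\end{equation}

\subsection{Application of Lemma \ref{l:deg} and proof of Theorem \ref{thm:main}}

It remains to put the sharp crest back and to remove the artificial terms. On $|q|\le L+1$ the function $z=U+v-\chi_0w$ is $O(E)$ in $C^{3,\gamma}$. Let $\chi_1$ be an even cut-off function equal to $0$ for $|q|\le L$ and to $1$ for $|q|\ge L+\frac12$. We define
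\[
\Phi=\cF(w,r)-\cF(w+\chi_1z,r)\ \text{ for }|q|\le L+1,\qquad\Phi=0\ \text{ otherwise}.
\]
Clearly $\Phi=0$ for $|q|\le L$. For $L+\frac12\le|q|\le L+1$ we have $w+\chi_1z=U+v$, so $\Phi=0$ there by \eqref{eq:chain}. Thus $\|\Phi\|_{Y^1}\le CE$, and $\Phi\in\cB$ for small $E$.

Next we define $\Psi$, with values in $\cK$, by
\[
\tau_j\mapsto\tau_j-\pi_j-b_j,\qquad y_j\mapsto y_j+\frac{\FF_j-\FF_-(r)}E-1,
\]
followed by the projections onto $J^{\sigma_j}$ and $[-1,1]$. Both maps are continuous on $\Sigma_t\times\cK$. By Proposition \ref{p:sharp} and \eqref{eq:inv}, Lemma \ref{l:deg} applies to $\cG_t$ on a neighbourhood of $\Sigma_t$, with the set $\cB\times\{0\}$. It gives parameters such that
\[
\cF(w,r)=\Phi,\qquad\xi=\Psi .
\]

For small $E$, relations \eqref{eq:ends} and \eqref{eq:Sj} and the bound $b_j=O(E)$ show that $\Psi$ moves the ends of every interval strictly inwards. So all $\tau_j$ and $y_j$ are interior points, and
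\begin{equation}\label{eq:fixed}
\pi_j+b_j=0,\qquad\FF_j=\FF_-(r)+E .
\end{equation}
We put $h=H^r+(w+\chi_1z)(\cdot-x_j)$ on the sets $|q-x_j|\le L+1$ with $\sigma_j=0$, and $h=H^r+U+v$ elsewhere. The two definitions agree near the ends of these sets. If $\sigma$ has more than one zero, this uses the periodicity of $U+v$.

On these sets $h$ solves \eqref{sys:h}, because $\cF(w,r)=\Phi$. Outside them, \eqref{eq:chain} and \eqref{eq:fixed} give $\cF(h-H^r,r)=\sum c_jZ_j$. By \eqref{eq:dS}, for $\sigma_j\neq0$,
\[
0=\FF_j-\FF_{j-1}=c_j\int_SZ_jh_q .
\]
The integral is nonzero, since $h$ is close to a solitary wave centred at $x_j$. Hence $c_j=0$. Therefore $h$ solves \eqref{sys:h} in the whole strip and has flow force $\FF_-(r)+E$.

The required smallness of $E$ does not depend on $t$. We fix such an $E<E_1$ and let $t\to0$ in $\cT$. Along a subsequence, $r$ and all $x_j$ converge. Outside the sets $|q-x_j|\le L-2$ with $\sigma_j=0$, the solutions are uniformly bounded in $C^{3,\gamma}$ and $h_p$ is bounded away from zero. On $|q-x_j|\le L$ with $\sigma_j=0$ they are humps with crest depth $t$, and Proposition \ref{p:comp}(ii) applies. The limit is an even highest wave with flow force $\FF_-(r)+E$ and with property (ii). Property (i) follows from \eqref{eq:gaps}. Property (iii) follows from the choice of $J^i$ and $I$ in Section \ref{s:smooth}, and (iv) from the definition of $\Sigma_t$. Property (v) is part of Lemma \ref{l:chain}. \qed

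\begin{proof}[Proof of Corollary \ref{cor:main}]
The heights $\eta^i(0)=r_*-t^i$ are distinct and lie strictly between $d_-(r_*)$ and $r_*$. Fix a level $y_*$ between $d_-(r_*)$ and the smallest of them. If $\varepsilon$ is small, then by (iii) and (iv) each $K_j$ contains exactly one component of the set $\{\eta>y_*\}$. The maximum of $\eta$ on this component determines $\sigma_j$. So different patterns give waves which are not translates of each other.

For $N\geq2$ there are uncountably many patterns with a single zero. The corresponding waves are not periodic, since they have only one stagnation point. They are not solitary, since $\eta$ has no limit at infinity. Finally, there are $N^{\lfloor n/2\rfloor}$ patterns whose zero set is $n\Z$, and they give the periodic waves.
\end{proof}

\end{document}
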